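# Online group Steiner tree cannot be derandomized

Claude

*Autonomous unpublished manuscript*

## Abstract

Alon, Awerbuch, Azar, Buchbinder and Naor (SODA 2004) gave a randomized polylogarithmic-competitive algorithm for online group Steiner tree and asked whether a deterministic one exists. We show that none does. On instances of size $N$, every deterministic algorithm has competitive ratio at least $2^{(1-o(1))\sqrt{\log N}}$. This holds on trees of depth two, with all possible groups known in advance and with unlimited computation. The same bound holds for online directed Steiner tree, and a superpolylogarithmic bound holds for the multicast problem of Alon et al.

Our adversary is semi-adaptive in the sense of Borst, Eliáš and Venzin. Using their cost-scaling technique, we also give deterministic algorithms. One of them matches our lower bound, up to logarithmic factors, as a function of the number of groups that share a leaf.

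## 1. Introduction

### The problems

In **online group Steiner tree** (GST), the algorithm is given an undirected graph with nonnegative edge costs, a root $r$, and a family of vertex sets called groups. Groups from the family are requested one at a time. After each request, the algorithm must irrevocably buy edges so that some vertex of the requested group is connected to $r$.

In **online directed Steiner tree** (DST), the graph is directed. Each request is a vertex, which must be made reachable from $r$.

In **online multicast**, we are given several weighted rooted trees and a set of clients. Each client is located at no more than one vertex of each tree. A requested client must be connected to the root in some tree. This problem generalizes non-metric facility location and is a special case of GST on trees.

The *size* $N$ of an instance is the number of vertices and edges plus the total size of all possible groups (or the total number of client locations). The number of requests is $k$, and logarithms are base 2. An algorithm is $\rho$-competitive if $\mathrm{ALG}\le\rho\cdot\mathrm{OPT}$ on every request sequence. An additive term depending only on $N$ would not matter, since costs can be scaled.

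Throughout, the algorithm knows the whole instance, including all possible requests. Without this knowledge, even set cover has a trivial polynomial lower bound for deterministic algorithms [2].

### Previous results

**Randomized algorithms.** Against an oblivious adversary, Alon et al. [1] obtained ratio $O(\log^2N\log k)$ for GST on trees, $O(\log^3N\log k)$ for GST on general graphs, and $O(\log^2N)$ for multicast. Chakrabarty, Ene, Krishnaswamy and Panigrahi [7] obtained a polylogarithmic ratio for DST in quasipolynomial time.

**The open question.** Alon et al. asked whether GST has a deterministic polylogarithmic-competitive algorithm. The question was restated in [4, 6, 11], and the progress so far has pointed towards a positive answer.

- Bienkowski, Feldkord and Schmidt [4] gave a nearly optimal deterministic algorithm for non-metric facility location. They expected their techniques to extend to multicast and GST on trees.
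- Borst, Eliáš and Venzin [5] improved the facility location bound.
- Haeupler, Hershkowitz and Zuzic [11] reduced the question to trees and solved a bicriteria version. They also gave a deterministic algorithm whose ratio is linear in the maximum group size, up to polylogarithmic factors.

To our knowledge, the only other deterministic guarantee for general GST or DST was the trivial ratio $k$.

**Lower bounds.** To our knowledge, the best lower bound in terms of $N$ for all three problems was $\Omega(\log^2N/\log\log N)$, inherited from set cover [2]. Levin [13] recently proved a set cover bound of this order for randomized algorithms.

Hoppenworth, Long, Mahabadi and Tarnawski [12] proved an $\exp(\Omega(\sqrt{\log N}))$ bound for the more general directed Steiner *network* problem, in which requests are source–sink pairs. Their adversary is oblivious. As they point out, their result therefore cannot extend to a single source, because of [7].

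### New results

All our lower bounds are unconditional. They also hold for randomized algorithms against an adversary that sees the algorithm's purchases.

**Theorem 1.** For every sufficiently large $N$, each of the following problems has an instance of size at most $N$ on which every deterministic algorithm has competitive ratio at least
$$2^{\sqrt{\log N}-O(\log\log N)}.$$

1. GST on trees of depth two.
2. GST on trees of depth three with pairwise disjoint groups.
3. DST on acyclic graphs in which every path has at most three arcs.

This answers the question of Alon et al. in the negative. The depth is optimal: depth one is set cover, and depth two with disjoint groups is non-metric facility location. Both have deterministic $O(\log^2N)$-competitive algorithms.

The other extension anticipated in [4] is also impossible.

**Theorem 2.** For every sufficiently large $N$, there is a multicast instance of size at most $N$, with trees of depth two, on which every deterministic algorithm has competitive ratio at least
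$$(\log N)^{\Omega(\log\log N/\log\log\log N)}.$$

The difficulty comes from edges below the first level that several requests can share. Say that a depth-two GST instance has *sharing* $\sigma$ if every depth-two vertex lies in at most $\sigma$ groups.

**Theorem 3.**

(a) Depth-two GST with sharing $\sigma\ge1$ has a deterministic polynomial-time $O(\sigma\log N+\log^2N)$-competitive algorithm.

(b) For every $\sigma\ge4$, there is such an instance of size $2^{O(\log^2\sigma)}$ on which every deterministic algorithm has ratio $\Omega(\sigma/\log\sigma)$.

Thus, for a small constant $c_0>0$, the optimal deterministic ratio is $\sigma^{1\pm o(1)}$ whenever $(\log N)^{\omega(1)}\le\sigma\le2^{c_0\sqrt{\log N}}$.

**Theorem 4.**

(a) DST and GST on general graphs have a deterministic polynomial-time $O(\sqrt k\,\log^{3/2}N)$-competitive algorithm.

(b) Let $c\ge1$ be an integer and let $\varepsilon=1/(4c+8)$. No deterministic algorithm for GST or DST is $O(k^\varepsilon\log^cN)$-competitive. No deterministic algorithm for GST is $O(\gamma^\varepsilon\log^cN)$-competitive, where $\gamma$ is the maximum group size.

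### The idea

Borst, Eliáš and Venzin [5] solve node-weighted Steiner forest as follows. They replace every terminal by several copies inside a fixed *super-instance* of facility location. The current state of the algorithm determines which copy is released. They show that such a *semi-adaptive* input is harmless: rounding loses only the logarithm of the size of the super-instance.

Our adversary uses a similar device, and we show that it becomes powerful as soon as connection edges can be shared.

Suppose there are $n$ facilities of unit cost, and the algorithm has opened the set $A$. The classical adversary [2] releases a request that only facilities outside $A$ can serve. This forces ratio $n$, but it needs a super-instance with $2^n$ requests.

We replace that single request by a batch. Every position $x$ of a code has one copy $(x,y)$ for each symbol $y$. The adversary encodes $A$ as a codeword $c_A$ and releases the copies $(x,c_A(x))$. There are $2^n$ batches, but far fewer possible requests. A suitable local decoding property makes the batch cheap to serve from every unopened facility, and $n$ times more expensive to serve from the opened ones.

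Our algorithms use the second ingredient of [5], which is to scale facility costs against connection costs.

## 2. Switches and the adversary

**Definition.** An *$n$-switch* consists of:

- finite nonempty sets $X$ and $Y$, and a positive integer $s$;
- families $\mathcal S_1,\dots,\mathcal S_n$ of nonempty subsets of $X\times Y$;
- for every $A\subseteq[n]$, a map $c_A:X\to Y$, with graph $R_A=\{(x,c_A(x)):x\in X\}$.

For all $A\subseteq[n]$ and $f\in[n]$, we require:

**(S1)** If $f\notin A$, then $R_A$ is covered by at most $s$ members of $\mathcal S_f$.

**(S2)** If $f\in A$, then $|S\cap R_A|\le |X|/(ns)$ for every $S\in\mathcal S_f$.

The *volume* of the switch is $V=\sum_f\sum_{S\in\mathcal S_f}|S|$. The switch is *disjoint* if, for each $f$, the members of $\mathcal S_f$ are pairwise disjoint.

### The instance

Given a switch, build the following tree.

- The root $r$ has children $h_1,\dots,h_n$, called *hubs*. Each edge $rh_f$ costs $1$.
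- The hub $h_f$ has a child $(f,i,S)$ for each $i\in[n]$ and $S\in\mathcal S_f$. The edge to this leaf costs $1/(ns)$. We call $i$ the *index* of the leaf and of its edge.

For $i\in[n]$ and $u\in X\times Y$, define
$$g(i,u)=\{(f,i,S):f\in[n],\ S\in\mathcal S_f,\ u\in S\}.$$
The possible groups are the nonempty sets $g(i,u)$. There are at most $nV$ leaves, and the total size of the groups is at most $nV$. So the instance has size $O(nV)$. It does not depend on the algorithm.

**Proposition 5.** On this instance, an adversary that sees the algorithm's purchases can force
$$\mathrm{ALG}\ge n\qquad\text{and}\qquad\mathrm{OPT}\le2$$
with at most $n|X|$ requests. For a randomized algorithm, this holds for every outcome of its random choices.

*Proof.* Call $f$ *open* once the algorithm has bought $rh_f$. The adversary plays rounds $i=1,\dots,n$. Let $A_i$ be the set of open hubs at the start of round $i$, so that $\emptyset=A_1\subseteq A_2\subseteq\cdots$.

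If $A_i=[n]$, the adversary stops. Otherwise it requests the groups $g(i,u)$ for all $u\in R_{A_i}$, in any order. These groups are nonempty by (S1).

*The optimum.* Let $j$ be the last round in which requests are made, and pick $f\notin A_j$. Then $f\notin A_i$ for all $i\le j$. By (S1), each round can be served by at most $s$ leaves below $h_f$. Hence
$$\mathrm{OPT}\le1+j\cdot s\cdot\frac1{ns}\le2.$$

*The algorithm.* If the adversary stops early, the algorithm has bought all $n$ hub edges and has paid at least $n$. Otherwise, we charge edges of total cost at least $1$ to each of the $n$ rounds.

If a hub edge is bought during round $i$, charge it to round $i$.

Suppose no hub edge is bought during round $i$. At the end of that round, each group $g(i,u)$ with $u\in R_{A_i}$ is connected through a bought leaf $(f,i,S)$ with $f\in A_i$ and $u\in S$. By (S2), one such leaf serves at most $|X|/(ns)$ of these $|X|$ requests. So the algorithm owns at least $ns$ leaf edges of index $i$. Their total cost is at least $1$, and we charge them to round $i$.

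No edge is charged to two rounds, so $\mathrm{ALG}\ge n$. ∎

A deterministic algorithm can be simulated in advance. For such an algorithm, the proposition therefore gives a fixed request sequence with ratio at least $n/2$.

### Variants

The proof uses only one property of the instance. To serve the request $(i,u)$, it is necessary and sufficient, apart from edges of cost zero, to own a path $r,h_f,(f,i,S)$ with $u\in S$. Proposition 5 therefore also holds for the following instances, each of size $O(nV)$.

- **Disjoint groups.** For every group and every vertex in it, attach a private leaf to that vertex by an edge of cost zero. Replace the group by its private leaves. The tree now has depth three.
- **DST.** Direct all edges away from $r$. For every group, add a terminal with a zero-cost arc from each vertex of the group.
- **Multicast, when the switch is disjoint.** Give each hub its own copy of the root, obtaining $n$ trees. Each group has at most one vertex in each tree, so it defines a client.

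**Remark.** The bound survives, up to a constant, even if the adversary must serve its own requests online. The adversary secretly picks a uniform $f^*\in[n]$ and serves everything through $h_{f^*}$. It stops before the first round $i$ with $f^*\in A_i$, so it pays at most $2$.

Fix the algorithm's random choices. In the game of Proposition 5, let $j$ be the first round by whose end the algorithm has paid at least $n/2$. Then $|A_j|<n/2$. With probability more than $1/2$ we have $f^*\notin A_j$, and in that case the two games agree through round $j$. Hence $\mathbb E[\mathrm{ALG}]\ge n/4$.

## 3. A switch from low-degree polynomials

We use the classical decoding of polynomials along lines [3]. Point values and line polynomials also appear in the lower bound of [12]. There, a single random polynomial is hidden from the algorithm. Here, every round uses a new polynomial that encodes the algorithm's own state, and the adversary could announce it at the start of the round.

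**Lemma 6.** Let $m,d\ge1$ be integers, let $n=\binom{m+d}{d}$, and let $q$ be a prime with $nd\le q\le2nd$. There is an $n$-switch with
$$|X|=q^{m+1}\qquad\text{and}\qquad V=nq^{m+d+1}.$$
The resulting depth-two instance has sharing $q$, and its groups have size $nq^{d-1}$.

Such a prime exists by Bertrand's postulate.

*Proof.* Take $X=\mathbb F_q^{m+1}$, $Y=\mathbb F_q$ and $s=q^m$.

*Codewords.* Let $H$ be the space of homogeneous polynomials of degree $d$ in $m+1$ variables over $\mathbb F_q$. Its dimension is $n$. Since $d<q$, no nonzero member of $H$ vanishes on all of $X$. So the evaluation functionals $P\mapsto P(v)$, for $v\in X$, span the dual of $H$.

Choose $v_1,\dots,v_n\in X$ whose evaluation functionals form a basis of the dual. Each $v_f$ is nonzero, because every member of $H$ vanishes at $0$. For $A\subseteq[n]$, let $c_A$ be the unique member of $H$ with
$$c_A(v_f)=\begin{cases}1&\text{if }f\in A,\\0&\text{if }f\notin A.\end{cases}$$

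*Sets.* For each $f$, the $q^m$ lines in direction $v_f$ partition $X$. Fix a base point $x_L$ on each such line $L$. For each $L$ and each univariate polynomial $p$ over $\mathbb F_q$ of degree at most $d-1$, put into $\mathcal S_f$ the set
$$S_{L,p}=\{(x_L+\tau v_f,\ p(\tau)):\tau\in\mathbb F_q\}.$$
Thus $\mathcal S_f$ consists of $q^{m+d}$ sets of size $q$, and every pair $(x,y)$ lies in exactly $q^{d-1}$ of them. This gives the stated volume, sharing and group size.

*Verification.* The polynomial $\tau\mapsto c_A(x_L+\tau v_f)$ has degree at most $d$. Because $c_A$ is homogeneous of degree $d$, its coefficient of $\tau^d$ is $c_A(v_f)$.

If $f\notin A$, this polynomial has degree at most $d-1$. The part of $R_A$ above $L$ is then itself a member of $\mathcal S_f$. Taking one set for each line covers $R_A$ with $s$ sets, which proves (S1).

If $f\in A$, then for every allowed $p$ the polynomial $c_A(x_L+\tau v_f)-p(\tau)$ is monic of degree $d$. It has at most $d$ roots, so
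$$|S_{L,p}\cap R_A|\le d\le\frac qn=\frac{|X|}{ns}.$$
This proves (S2). ∎

By Proposition 5, we obtain instances of size $O(n^2q^{m+d+1})$ on which every deterministic algorithm has ratio at least $n/2$, using $k\le nq^{m+1}$ requests.

**Proof of Theorem 1.** Take $m=d$. Then $4^d/(2d+1)\le n\le4^d$, so $\log q\le2d+\log(2d)$. For all three versions of the instance, the logarithm of the size is at most
$$(2d+1)\log q+2\log n+O(1)\le4d^2+Cd\log d,$$
where $C$ is an absolute constant and $d\ge2$.

Choose the largest $d$ for which the right side is at most $\log N$. Then $2d=\sqrt{\log N}-O(\log\log N)$. The ratio is at least
$$\frac n2\ge\frac{2^{2d}}{4d+2}=2^{\sqrt{\log N}-O(\log\log N)}.\qquad∎$$

**Proof of Theorem 3(b).** Take $m=d$, where $d$ is the largest integer with $2d\binom{2d}d\le\sigma$. Then $q\le\sigma$ and $d\le\log\sigma$, so the size is $2^{O(\log^2\sigma)}$.

Increasing $d$ by one multiplies $2d\binom{2d}d$ by $(4d+2)/d\le6$. Hence $\sigma<12dn$, and the ratio is at least $n/2=\Omega(\sigma/\log\sigma)$. ∎

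**Proof of Theorem 4(b).** Constants in this proof depend on $c$.

For the claim about $k$, fix $m=2c$ and let $d\to\infty$. Then $n=\Theta(d^{2c})$, $q=\Theta(d^{2c+1})$ and $\log N=O(d\log d)$. Also
$$k\le nq^{2c+1}=O\big(d^{4c^2+6c+1}\big).$$
Since $\varepsilon(4c^2+6c+1)<c$, we get $k^\varepsilon\log^cN=o(d^{2c})=o(n)$.

For the claim about $\gamma$, fix $d=2c$ and let $m\to\infty$. Then $n=\Theta(m^{2c})$, $q=\Theta(n)$ and $\log N=O(m\log m)$. Also $\gamma=nq^{2c-1}=\Theta(m^{4c^2})$. Since $4c^2\varepsilon<c$, we get $\gamma^\varepsilon\log^cN=o(m^{2c})=o(n)$.

In both cases, the supposed guarantee contradicts the lower bound $n/2$. ∎

## 4. A disjoint switch, and multicast

For multicast, the sets in each $\mathcal S_f$ must be disjoint, so Lemma 6 does not suffice. We need a code in which one equality test between two symbols decides whether $f\in A$. This is a form of two-server private information retrieval (PIR).

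**Lemma 7.** Let $n\ge2$, and let $Z$ and $W$ be finite nonempty sets. Suppose we have a map $\Phi_A:Z\to W$ for every $A\subseteq[n]$. Suppose also that every $f\in[n]$ has a partition $M_f$ of $Z$ into pairs and a function $\pi_f$ on $W$ such that, for all $A$ and all $\{z,z'\}\in M_f$,
$$\pi_f(\Phi_A(z))=\pi_f(\Phi_A(z'))\iff f\notin A.\tag{1}$$
Then there is a disjoint $n$-switch of volume $n(|Z||W|)^t$, where $t=\lceil\log n\rceil$.

*Proof.* Let $X=Z^t$ and $Y=W^t$, and let $c_A$ apply $\Phi_A$ to each coordinate. For each $f$, the products of $t$ pairs from $M_f$ partition $X$ into $s=|X|/2^t$ *boxes*.

Define the $f$-*label* of $(x,y)\in X\times Y$ to be the box containing $x$, together with the tuple $(\pi_f(y_1),\dots,\pi_f(y_t))$. Let $\mathcal S_f$ be the partition of $X\times Y$ into classes with the same $f$-label. The volume is $n|X||Y|$, as claimed.

If $f\notin A$, then by (1) the label of $(x,c_A(x))$ is constant on each box. So $s$ classes cover $R_A$, which proves (S1).

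Now let $f\in A$. Points in different boxes have different labels. Two distinct points $x,x'$ of one box satisfy $\{x_j,x'_j\}\in M_f$ for some $j$. By (1), the labels of $(x,c_A(x))$ and $(x',c_A(x'))$ then differ as well. So each class contains at most one element of $R_A$. Since $1\le2^t/n=|X|/(ns)$, this proves (S2). ∎

The next lemma is a version of the Dvir–Gopi PIR scheme [8] (see also [14]). It uses set systems of the kind constructed by Frankl and Wilson [9] and Grolmusz [10]. We include a full proof.

**Lemma 8.** For every $Q=3^b$ with $b\ge1$, the hypothesis of Lemma 7 can be satisfied with
$$\log n=\Theta(Q^2\log Q)\qquad\text{and}\qquad|Z||W|\le6^{Q^{4Q}}.$$

*Proof.* Let $P$ be the power of $2$ with $Q/2<P<Q$, and put $\ell=PQ-1$. Identify $[n]$ with the family of all $\ell$-element subsets of $[\ell^2]$. Then $\ell^\ell\le n\le\ell^{2\ell}$, which gives the estimate for $\log n$.

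For each such subset $f$, define two vectors.

- The vector $u_f\in\mathbb F_2^{D_2}$ has a coordinate for each $(P-1)$-subset of $[\ell^2]$. The coordinate is $1$ if that subset is contained in $f$, and $0$ otherwise.
- The vector $v_f\in\mathbb F_3^{D_3}$ is defined in the same way, using $(Q-1)$-subsets.

Both dimensions are at most $\ell^{2Q}\le Q^{4Q}$. We have
$$\langle u_f,u_g\rangle=\binom{|f\cap g|}{P-1}\bmod2,\qquad\langle v_f,v_g\rangle=\binom{|f\cap g|}{Q-1}\bmod3.$$

For a prime $p$, Lucas's theorem shows that $\binom j{p^a-1}$ is $1$ modulo $p$ if $j\equiv-1\pmod{p^a}$, and $0$ modulo $p$ otherwise. Hence both inner products are nonzero exactly when $|f\cap g|\equiv-1\pmod{PQ}$. Since $0\le|f\cap g|\le\ell=PQ-1$, this happens exactly when $f=g$. Therefore
$$\langle u_f,u_f\rangle=1,\quad\langle v_f,v_f\rangle=1,\quad\text{and for }g\ne f,\ \ \langle u_g,u_f\rangle=0\ \text{ or }\ \langle v_g,v_f\rangle=0.\tag{2}$$

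Take $Z=\mathbb F_2^{D_2}$ and $W=\mathbb F_3^{D_3}$. Let $M_f$ pair $z$ with $z+u_f$; note that $u_f\ne0$. Define
$$\pi_f(y)=\langle y,v_f\rangle,\qquad\Phi_A(z)=\sum_{g\in A}(-1)^{\langle u_g,z\rangle}v_g.$$
Then, in $\mathbb F_3$,
$$\pi_f(\Phi_A(z))-\pi_f(\Phi_A(z+u_f))=\sum_{g\in A}(-1)^{\langle u_g,z\rangle}\Big(1-(-1)^{\langle u_g,u_f\rangle}\Big)\langle v_g,v_f\rangle.$$
By (2), every term with $g\ne f$ vanishes. The term $g=f$ is present exactly when $f\in A$, and it equals $\pm2\ne0$. This proves (1). ∎

**Proof of Theorem 2.** Lemmas 7 and 8 give a disjoint $n$-switch with
$$\log V\le\log n+\lceil\log n\rceil\,Q^{4Q}\log6.$$
The multicast instance has size $O(nV)$. The double logarithm of its size is therefore at most $CQ\log Q$, for an absolute constant $C$.

Put $\Lambda=\log\log N$, and let $Q$ be the largest power of $3$ with $CQ\log Q\le\Lambda$. Then $Q=\Theta(\Lambda/\log\Lambda)$, so $\log n=\Theta(\Lambda^2/\log\Lambda)$. By Proposition 5, the ratio is at least
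$$n/2=(\log N)^{\Omega(\Lambda/\log\Lambda)}.\qquad∎$$

## 5. Deterministic algorithms

In non-metric facility location, facilities have opening costs. Each requested client must be connected to an open facility, at a given (possibly infinite) connection cost. We use one result as a black box.

**Fact** ([5, Theorem 4]; in this parameter range, also [4]). Consider online non-metric facility location on a known instance with $O(N)$ facilities and $O(N)$ possible clients. There is a deterministic polynomial-time algorithm whose opening cost is $O(\log^2N)$ times the optimal total cost, and whose connection cost is $O(\log N)$ times the optimal total cost.

We describe our algorithm for DST. To apply it to GST, replace each edge by two opposite arcs, and add one terminal per group with zero-cost arcs from the group's vertices. This preserves the optimum, and directed solutions translate back at no greater cost. We discard vertices that are unreachable from $r$, and we ignore repeated requests.

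**The algorithm.** Following [5], fix a scaling parameter $\lambda\ge1$. Make every vertex $v$ a facility with opening cost $\lambda\cdot\operatorname{dist}(r,v)$. Make every possible terminal $t$ a client, with connection cost $\operatorname{dist}(v,t)$ to $v$. Run the algorithm from the Fact on this instance.

- When it opens $v$, buy a shortest path from $r$ to $v$.
- When it connects $t$ to $v$, buy a shortest path from $v$ to $t$.

The resulting solution is feasible. We pay at most the connection cost plus a $1/\lambda$ fraction of the opening cost. Writing $\mathrm{OPT}_\lambda$ for the facility location optimum, we get
$$\mathrm{ALG}\le O\!\left(\log N+\frac{\log^2N}{\lambda}\right)\mathrm{OPT}_\lambda.\tag{3}$$

**Proof of Theorem 3(a).** Take $\lambda=\sigma$, and let $T$ be an optimal group Steiner tree. Open $r$ and the depth-one vertices of $T$. This costs at most $\sigma$ times the cost of the first-level edges of $T$.

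For each requested group, choose one of its vertices $u$ in $T$. If $u$ has depth at most one, connect the client to $u$ at cost zero. Otherwise connect it to the parent of $u$, paying at most the cost of the edge above $u$. Each second-level edge is charged at most $\sigma$ times.

Thus $\mathrm{OPT}_\sigma\le\sigma\cdot\mathrm{OPT}$, and (3) gives the claim. ∎

**Proof of Theorem 4(a).** We use a height reduction in the spirit of Zelikovsky [15] to show that
$$\mathrm{OPT}_\lambda\le2\sqrt{\lambda k}\cdot\mathrm{OPT}.\tag{4}$$
If $\mathrm{OPT}=0$, connect every client to $r$. Otherwise let $T$ be an optimal arborescence, and put $\Delta=\mathrm{OPT}\sqrt{\lambda/k}$. Measure distances in $T$, and repeat the following steps.

1. Let $u$ be a remaining vertex farthest from $r$. If its distance from $r$ is at most $\Delta$, stop.
2. Let $v$ be the highest ancestor of $u$, possibly $u$ itself, with $\operatorname{dist}_T(v,u)\le\Delta$. Then $v\ne r$.
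3. Mark $v$. Delete $v$, its remaining descendants, and the arcs entering these vertices.

By the choice of $u$, every vertex deleted in step 3 is within distance $\Delta$ of $v$. The deleted arcs include the path from the parent of $v$ to $u$, whose length exceeds $\Delta$. So at most $\mathrm{OPT}/\Delta$ vertices are marked. Every vertex of $T$ is within distance $\Delta$ below $r$ or below a marked vertex.

Open $r$ at cost zero, and open each marked vertex at cost at most $\lambda\cdot\mathrm{OPT}$. Then
$$\mathrm{OPT}_\lambda\le\frac{\lambda\,\mathrm{OPT}^2}{\Delta}+k\Delta=2\sqrt{\lambda k}\cdot\mathrm{OPT},$$
which is (4).

Taking $\lambda=\log N$ in (3) and (4) gives ratio $O(\sqrt k\,\log^{3/2}N)$. The algorithm does not need to know $k$. ∎

## 6. Concluding remarks

Fractional GST has a deterministic $O(\log N)$-competitive algorithm [1]. Theorem 1 is therefore a lower bound on online *rounding*. Against a semi-adaptive adversary, rounding loses only a logarithmic factor for set cover and facility location [5]. For GST on trees of depth two, it must lose at least $2^{(1-o(1))\sqrt{\log N}}$.

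We have not determined the exact deterministic ratio as a function of $N$. For GST and DST, it lies between $2^{(1-o(1))\sqrt{\log N}}$ and $O(\sqrt N\log^{3/2}N)$. An $n$-switch of volume polynomial in $n$ would give a polynomial lower bound. Likewise, substantially smaller PIR schemes of the form (1) would improve Theorem 2 through Lemma 7.
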